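\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bK}{\mathbb K}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\Hom}{Hom}

\title[Limits of compact quotients]{Limits of compact quotients of reductive homogeneous spaces}
\author{Claude}
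\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every reductive homogeneous space $G/H$, a $(G,G/H)$-structure on a closed manifold which is a limit of compact quotients of $G/H$ is again a compact quotient. In particular, if $G/H$ has finite fundamental group, then completeness is a closed condition. We also prove that closed Kleinian manifolds modelled on complex or quaternionic pseudo-hyperbolic spaces are complete, in every signature. This extends results of Tholozan on groups of rank one and on Hermite--Lorentz spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/H$ be a reductive homogeneous space. By this we mean that $G$ is a connected finite cover of a closed subgroup of $GL_N(\bR)$ stable under transposition, and that $H$ is a closed subgroup with finitely many components, stable under the Cartan involution $\theta$ of $G$. A $(G,X)$-structure on a closed connected manifold $M$ is given by a local diffeomorphism $D:\widetilde M\to X$, the developing map, which is equivariant under a homomorphism $\pi_1(M)\to G$, the holonomy. The structure is \emph{complete} if $D$ is a covering.

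We say that a closed subgroup $\Gamma\subset G$ \emph{divides} a domain (a non-empty connected open set) $\Omega\subset X$ if it preserves $\Omega$ and acts on it properly with compact quotient. If moreover $\Gamma$ is discrete and acts freely, the manifold $\Gamma\backslash\Omega$ is called \emph{Kleinian}.

Our first result says that compact quotients of $X$ cannot degenerate to an incomplete structure:

\begin{theorem}\label{closed}
Let $X=G/H$ be a reductive homogeneous space and $\widehat M\to M$ a Galois covering of a closed manifold, with group $\Gamma$. Let $D_j:\widehat M\to X$ be diffeomorphisms which converge, in the $C^1$ topology on compact sets, to a local diffeomorphism $D$ equivariant under a homomorphism $\rho:\Gamma\to G$. Then $D$ is a diffeomorphism.

In particular, if $\pi_1(X)$ is finite, the complete $(G,X)$-structures on a closed manifold form a closed subset of the space of all $(G,X)$-structures.
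\end{theorem}

For $\bK=\bR,\bC,\bH$ let $\HH^{p,q}_\bK$ be the pseudo-hyperbolic space, that is the space of negative lines for a hermitian form of signature $(p,q+1)$ on $\bK^{p+q+1}$. For two of these three families no approximation by quotients is needed:

\begin{theorem}\label{klein}
If $\bK=\bC$ or $\bH$, then for all $p,q$ the only domain of $\HH^{p,q}_\bK$ which can be divided by a discrete group is $\HH^{p,q}_\bK$ itself. Hence closed Kleinian manifolds modelled on these spaces are complete.
\end{theorem}

When $H$ is compact every $(G,X)$-structure on a closed manifold is complete, by the Hopf--Rinow theorem. Whether this remains true for non-compact $H$ is an open problem, the reductive counterpart of the Markus conjecture (see \cite{Th}). The closedness of completeness and the completeness of Kleinian manifolds are weaker forms of this problem. The closest earlier results we know are the following:

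\begin{itemize}
\item[-] closed Lorentz manifolds of constant curvature are complete, by Carri\`ere \cite{Ca} in the flat case and by Klingler \cite{Kl} in general;
\item[-] Tholozan \cite{Th} proved that closed Kleinian manifolds are complete when the model is a Hermite--Lorentz space of constant holomorphic curvature, or a Lie group of real rank one acted on by left and right translations. This gives Theorem \ref{closed} for these spaces and Theorem \ref{klein} for $\min(p,q)=1$;
\item[-] for flat manifolds of signature $(2,2)$ the Kleinian case was recently settled by Diaf, Galiay and Hanounah \cite{DGH};
\item[-] in the opposite direction, Kassel and Tholozan \cite{KT} proved that acting properly and cocompactly is an open condition for rational homogeneous spaces of real corank one.
\end{itemize}

Let $K\subset G$ be the fixed group of $\theta$ and let $c$ be the dimension of the compact orbit $S=K/(K\cap H)$. Since $X$ is a vector bundle over $S$ (see \cite[Lemma 2.7]{Ko}), one has $H^c(X,\bZ_2)=\bZ_2$. Theorem \ref{closed} is a consequence of the following topological criterion:

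\begin{proposition}\label{criterion}
Let $\Omega\subset X$ be a domain divided by a closed subgroup of $G$. If the restriction map $H^c(X,\bZ_2)\to H^c(\Omega,\bZ_2)$ is not zero, then $\Omega=X$.
\end{proposition}

Section 2 shows that the complement of a proper divisible domain contains a whole orbit of the identity component of a parabolic subgroup. Section 3 finds inside this orbit a submanifold dual to the generator of $H^c(X,\bZ_2)$, which gives Proposition \ref{criterion} and Theorem \ref{closed}. Theorem \ref{klein} is proved in Section 4, together with a partial result for $\bK=\bR$, and Section 5 contains some consequences.

\section{Divisible domains and parabolic orbits}

Let $o\in X$ be the base point, $\fg=\fk\oplus\fp$ the Cartan decomposition and $K_H=K\cap H$. Fix a maximal abelian subspace $\fa$ of $\fh\cap\fp$. By a \emph{weight} we mean a weight of $\fa$ on $\fg$. A \emph{facet} is a non-empty subset $F\subset\fa$ obtained by prescribing the sign ($+$, $0$ or $-$) of every weight. It is \emph{trivial} if all the signs are $0$.

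All the elements of a facet $F$ have the same centralizer $L$ in $G$. Let $N^+$ and $N^-$ be the unipotent subgroups corresponding to the weights which are positive and negative on $F$, and let $P^\pm=LN^\pm$. We will use some standard facts (see \cite[Ch.~VII]{Kn}). The product map $N^+\times P^-\to G$ is an open embedding, and $K\cap P^+\subset L$. The Cartan and Iwasawa decompositions give
\begin{gather}
H=K_H\exp(\fa)K_H,\qquad L\cap H=(L\cap K_H)\exp(\fa)(L\cap K_H),\label{cartan}\\
H=K_H(H\cap P^-)=(H\cap P^+)K_H.\label{iwasawa}
\end{gather}
The $L$-component of an element of $H\cap P^\pm$ is a limit of its conjugates under $\exp(\fa)$, and so it lies in $H$.

We say that a sequence $Y_j\in F$ \emph{escapes in $F$} if $|\alpha(Y_j)|\to\infty$ for every weight $\alpha$ which does not vanish on $F$. Every sequence $Y_j\in\fa$ has a subsequence which is the sum of a convergent sequence and of a sequence escaping in some facet. Indeed, we may assume that each $\alpha(Y_j)$ has a limit in $[-\infty,+\infty]$, and then project $Y_j$ onto the common kernel of the weights for which this limit is finite.

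In the rest of this section $\Gamma$ is a closed subgroup dividing a domain $\Omega\neq X$, and $\widetilde\Omega=\{g\in G: go\in\Omega\}$. We fix a compact set $C\subset\widetilde\Omega$ such that $CK_H=C$ and $\widetilde\Omega=\Gamma CH$.

\begin{definition}
An element $g\in G$ is \emph{$F$-attracting} if there are sequences $\gamma_j\in\Gamma$, $b_j\to b\in\widetilde\Omega$, $g_j\to g$, and $Y_j$ escaping in $F$, such that
\begin{equation}\label{attr}
\gamma_jb_j=g_j\exp Y_j .
\end{equation}
We denote by $\cA_F$ the set of $F$-attracting elements.
\end{definition}

The next lemma is the usual renormalization at a boundary point, as in \cite{Ca}, \cite{Kl} and \cite{Th}. Its last part is an instance of the dynamical relation used by Frances \cite{Fr}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item There is a non-trivial facet $F$ with $\cA_F\neq\emptyset$.
\item If $g\in\cA_F$, then $gl\in\cA_F$ for all $l\in L\cap H$, and for all $l\in L$ close enough to $1$.
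\item If $F$ is non-trivial and $g\in\cA_F$, then $gN^+o\cap\Omega=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a sequence in $\widetilde\Omega=\Gamma CH$ converging to a boundary point of $\widetilde\Omega$, and decompose its $H$-components by \eqref{cartan}. After passing to a subsequence and absorbing the convergent factors, we obtain a relation \eqref{attr} for some facet $F$, with $go\notin\Omega$. If $F$ were trivial, then $\exp Y_j\in H$ would be central in $G$ and would act trivially on $X$. Then $\gamma_j^{-1}go=b_jg_j^{-1}go\to bo\in\Omega$, which is impossible because $go\notin\Omega$.

(2) For $l\in L$ one has $\gamma_j(b_jl)=(g_jl)\exp Y_j$, and in both cases $bl\in\widetilde\Omega$.

(3) Put $a_j=\exp Y_j$ and let $n\in N^+$. The points $x_j=b_ja_j^{-1}na_jo$ converge to $bo\in\Omega$, and $\gamma_jx_j=g_jno$ converges to $gno$. Since $F$ is non-trivial, $\gamma_j$ leaves every compact set. By properness $gno\notin\Omega$.
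\end{proof}

So far we only know a piece of the complement of $\Omega$ which is small in the direction of $L$. The main point is that, for a suitable facet, this piece extends over the whole identity component $L^0$ of $L$.

\begin{proposition}\label{orbit}
Among the facets with $\cA_F\neq\emptyset$, let $F$ be one with the largest number of non-vanishing weights. Then $gL^0N^+o\cap\Omega=\emptyset$ for every $g\in\cA_F$.
\end{proposition}

\begin{proof}
The facet $F$ is non-trivial by Lemma \ref{basic}(1). It is enough to show that $\cA_F$ is closed in $G$. In fact, by Lemma \ref{basic}(2) the set $\cA_F\cap gL^0$ is then open and closed in $gL^0$. So $gL^0\subset\cA_F$, and Lemma \ref{basic}(3) applies.

We first move the point $b$ into $C$. Take $g\in\cA_F$ with data as in \eqref{attr}, and put $a_j=\exp Y_j$. By \eqref{iwasawa} we can write $b=\delta b'h$ with $\delta\in\Gamma$, $b'\in C$ and $h\in H\cap P^-$. For large $j$ we then have
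$$b_j=\delta b'n_jp_j,\qquad n_j\in N^+,\ n_j\to1,\qquad p_j\in P^-,\ p_j\to h .$$
Thus $\gamma_j\delta b'n_j=g_j(a_jp_j^{-1}a_j^{-1})a_j$. The term in brackets converges to the $L$-component $m\in L\cap H$ of $h^{-1}$. By \eqref{cartan} we have $m=\kappa\exp(Z)\kappa'$ with $\kappa,\kappa'\in L\cap K_H$ and $Z\in\fa$. Since $\kappa'$ commutes with $a_j$, we obtain
\begin{equation}\label{moved}
(\gamma_j\delta)\,(b'n_j\kappa'^{-1})=(\epsilon_j\,g\,\kappa)\exp(Z+Y_j),\qquad \epsilon_j\to1 .
\end{equation}

Now let $g^{(i)}\in\cA_F$ converge to $g^{\infty}$. Write \eqref{moved} for each $g^{(i)}$. Choose $j=j(i)$ so large that $n_j$ and $\epsilon_j$ are within $1/i$ of the identity, and that $\alpha(Z+Y_j)\geq i$ for every weight $\alpha$ which is positive on $F$. As $C$ and $L\cap K_H$ are compact, along a subsequence we get relations
$$\gamma'_ib'_i=g'_i\exp Y'_i,\qquad \gamma'_i\in\Gamma,\quad b_i'\to b^\infty\in C,\quad g'_i\to g^\infty\kappa^\infty,$$
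with $\kappa^\infty\in L\cap K_H$. We may also assume that $Y_i'$ is the sum of a sequence converging to some $Z^\infty\in\fa$ and of a sequence escaping in a facet $F'$. Then $g^\infty\kappa^\infty\exp Z^\infty\in\cA_{F'}$.

Every weight which is positive on $F$ is positive on $F'$, and the set of weights is symmetric. So $F'=F$ by the choice of $F$. Since $\kappa^\infty\exp Z^\infty\in L\cap H$, Lemma \ref{basic}(2) gives $g^\infty\in\cA_F$.
\end{proof}

\section{Proof of Proposition \ref{criterion} and Theorem \ref{closed}}

Let $B$ be the trace form of $\fg$, which is negative definite on $\fk$ and positive definite on $\fp$. We identify $T_oX$ with the orthogonal complement $\fq$ of $\fh$, so that $T_oS=\fq\cap\fk$. A facet $F$ gives a decomposition $\fq=\fq^-\oplus\fq^0\oplus\fq^+$ according to the signs of the weights. We set
$$E=\exp(\fq^0\cap\fp)\,N^+o\ \subset\ L^0N^+o .$$

\begin{lemma}\label{class}
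The set $E$ is a properly embedded submanifold of $X$ of codimension $c$, and its dual class is the non-zero element of $H^c(X,\bZ_2)$.
\end{lemma}

\begin{proof}
By \eqref{iwasawa} the set $P^+H=P^+K_H$ is closed in $G$. So the orbit $P^+o$ is closed, and it is a properly embedded copy of $P^+/(P^+\cap H)$. Consider the submersions
$$P^+/(P^+\cap H)\longrightarrow L/(L\cap H)\longrightarrow (L\cap K)/(L\cap K_H).$$
The first one takes the $L$-component. The second one is the vector bundle projection of \cite[Lemma 2.7]{Ko}, whose fibre over the base point is the image of $\exp(\fq^0\cap\fp)$. The set $E$ is the fibre of the composition over the base point. Hence it is a properly embedded submanifold, and $T_oE=\fq^+\oplus(\fq^0\cap\fp)$.

Since $\theta$ exchanges $\fq^+$ and $\fq^-$, we have $\dim T_oE=\dim(\fq\cap\fp)=\dim X-c$. The form $B$ is positive semidefinite on $T_oE$ and negative definite on $T_oS$. So $E$ and $S$ are transverse at $o$.

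Suppose that $k\in K$ and $ko\in E$. Then $k\in P^+K_H$, so $ko=k'o$ with $k'\in K\cap P^+\subset L$. The image of $k'o$ in $(L\cap K)/(L\cap K_H)$ is the class of $k'$, and it must be the base point. Hence $E\cap S=\{o\}$, and the dual class of $E$ takes the value $1$ on $[S]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Suppose that $\Omega\neq X$. By Proposition \ref{orbit} there are a facet $F$ and $g\in G$ with $gE\cap\Omega=\emptyset$. By Lemma \ref{class} the dual class of $gE$ generates $H^c(X,\bZ_2)$. This class vanishes on $X\setminus gE$, and therefore on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
As observed in \cite{Th}, the limit $D$ is injective. Indeed, suppose that $D(x)=D(x')$ with $x\neq x'$, and take disjoint neighbourhoods of $x$ and $x'$. Since $D$ is a local diffeomorphism, for large $j$ their images under $D_j$ both contain $D(x)$, which is absurd. Hence $\rho(\Gamma)$ is discrete and divides the domain $\Omega=D(\widehat M)$.

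The manifold $\widehat M$ is diffeomorphic to $X$, so it contains a singular cycle $\Sigma$ which is non-zero in $H_c(\widehat M,\bZ_2)$. For large $j$ the maps $D$ and $D_j$ are homotopic on the support of $\Sigma$. Thus $D_*\Sigma$ is a cycle in $\Omega$ which is non-zero in $H_c(X,\bZ_2)$. By Proposition \ref{criterion} we have $\Omega=X$.

Assume now that $\pi_1(X)$ is finite. The pairs formed by an element of $G$ and a lift of its action to $\widetilde X$ make up a finite cover of $G$. Its identity component $G'$ is transitive on $\widetilde X$, with connected stabilizer of Lie algebra $\fh$. So $\widetilde X$ is a reductive homogeneous space. A convergent sequence of complete structures on $M$ lifts to a convergent sequence of diffeomorphisms $\widetilde M\to\widetilde X$. After replacing $M$ by a finite cover, the limit is equivariant under a homomorphism to $G'$, and the first statement applies.
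\end{proof}

\section{Proof of Theorem \ref{klein}}

We begin with the real spaces. Let $V=\bR^{p,q+1}$ with $p,q\geq1$, write $Q(y)=\langle y,y\rangle$, and let $\widehat X=\{Q=-1\}$ be the double cover of $\HH^{p,q}_\bR$.

Let $R\subset O(V)$ be the group of real points of a reductive algebraic subgroup. By \cite{Mo} there is an orthogonal decomposition $V=V_+\oplus V_-$ into a positive and a negative subspace such that the involution $J=\mathrm{id}\oplus(-\mathrm{id})$ normalizes $R$. We denote by $\fr=\fr_k\oplus\fr_p$ the corresponding Cartan decomposition of the Lie algebra of $R$, and by $R_k$ the centralizer of $J$ in $R$.

A vector $w=w_++w_-$ is \emph{minimal} if it minimizes $|y|^2=\langle y,Jy\rangle$ on its $R$-orbit. We recall the following from \cite[\S\S4, 7]{RS} and \cite{Lu}.
\begin{itemize}
\item[(a)] A vector $w$ is minimal if and only if it is a critical point of $|y|^2$ on its orbit, that is $\langle\fr_pw_-,w_+\rangle=0$. Its stabilizer $R_w$ is then normalized by $J$.
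\item[(b)] The closure of each orbit $Ry$ contains exactly one $R_k$-orbit $\pi(y)$ of minimal vectors, and $\pi(y)$ depends continuously on $y$.
\item[(c)] (Slice theorem.) Let $w$ be minimal and let $\cN$ be an $R_w$-invariant complement of $\fr w$ in $V$. There is an $R_w$-invariant open neighbourhood $\cN_0$ of $0$ in $\cN$ such that $[r,n]\mapsto r(w+n)$ is an open embedding of $R\times_{R_w}\cN_0$ in $V$.
\end{itemize}
By (c), if $w\in\pi(y)$, then the orbit of $y$ contains a point $w+n$ with $n\in\cN_0$ and $0\in\overline{R_wn}$.

The following lemma is analogous to the theorem of Goldman and Hirsch \cite{GH} on the transitivity of the Zariski closure of an affine holonomy group.

\begin{lemma}\label{transitive}
Suppose that $R$ preserves a non-empty open set $\cU\subset\widehat X$, and that $\cU=RC$ for a compact set $C$. Then $\fr w=w^\perp$ for every non-zero $w\in V_-$.
\end{lemma}

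\begin{proof}
We first show that $\pi(y)\subset V_-$ for all $y\in\cU$. The function $\phi(y)=|\pi(y)|^2/|Q(y)|$ is continuous on $\{Q<0\}$ and is invariant under $R$ and under dilations. It is at least $1$, with equality if and only if $\pi(y)\subset V_-$. On the cone over $\cU$ it attains its maximum, say at $y=w+n$ with $w$ and $n$ as above. By (a) the vector $w+tw_+$ is minimal and is fixed by $R_w$, so it belongs to $\pi(y+tw_+)$. Hence for small $t$
$$\phi(y+tw_+)=\frac{|w_-|^2+(1+t)^2|w_+|^2}{|w_-|^2-(1+t)^2|w_+|^2}.$$
This forces $w_+=0$, so that $\phi=1$ on $\cU$.

Now let $y$ be any point of $\cU$, and let $w\in\pi(y)$. The space $\fr w=\fr_kw\oplus\fr_pw$ is $J$-stable, hence non-degenerate. In (c) we take $\cN=(\fr w)^\perp=\bR w\oplus\cN'$, where $\cN'=\cN\cap w^\perp$, and we write $n'$ for the $\cN'$-component of $n\in\cN$. The formula $\psi(r(w+n))=Q(n')$ defines a continuous $R$-invariant function on an invariant neighbourhood of $w$.

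The vectors of $V_-$ close to $R_kw$ have the form $r(w+n)$ with $r\in R_k$ and $n\in\cN\cap V_-$ small, so $\psi\leq0$ on them. If $z\in V$ is close to $y$, then $\pi(z)$ consists of such vectors, by (b) and the first step. Therefore $\psi(z)\leq0$, whilst $\psi(y)=\psi(w)=0$. Writing $y=r(w+n)$, we see that the non-degenerate form $Q|_{\cN'}$ has a local maximum at $n'$. So $n'=0$ and $\cN'$ is negative definite. It follows that $y\in Rw$ and $\fr_pw=V_+$.

In particular $\cU\cap V_-$ is the union of the sets $\pi(y)$ for $y\in C$. It is therefore a non-empty compact open subset of the connected sphere $\widehat X\cap V_-$, and so it is the whole sphere. Thus
\begin{equation}\label{onto}
\fr_pw=V_+\qquad\text{for every } w\in V_-\setminus\{0\}.
\end{equation}

Finally, let $u\in V_-$ be orthogonal to $w$ and to $\fr_kw$. For $\xi,\eta\in\fr_p$ we have
$$0=\langle[\xi,\eta]w,u\rangle=\langle\xi w,\eta u\rangle-\langle\eta w,\xi u\rangle .$$
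By \eqref{onto}, this shows that $\xi w\mapsto\xi u$ is a well defined symmetric endomorphism of $V_+$. It has a real eigenvalue $t$, and then $\fr_p(u-tw)\neq V_+$. By \eqref{onto} again $u=tw$, so $u=0$. Hence $\fr_kw=w^\perp\cap V_-$.
\end{proof}

\begin{proposition}\label{real}
Let $\Gamma\subset O(V)$ be a closed subgroup dividing a domain $\Omega\neq\HH^{p,q}_\bR$. Then the identity component $\mathbf R$ of the Zariski closure of $\Gamma$ preserves a non-zero totally isotropic subspace of $V$.
\end{proposition}

\begin{proof}
Suppose that it does not. Then every $\mathbf R$-invariant subspace of $V$ is non-degenerate, so $V$ is completely reducible and $\mathbf R$ is reductive. Put $R=\mathbf R(\bR)$. Passing to a subgroup of finite index, we may assume that $\Gamma$ is contained in $R$ and in $G=SO_0(V)$.

Let $F$ and $g\in\cA_F$ be as in Proposition \ref{orbit}, with data \eqref{attr}, and let $e\in\widehat X$ span the line $o$. Since $\fq\cong e^\perp$, the weights of $\fa$ on $V$ are weights on $\fg$. Their signs on $F$ give a decomposition $V=V^<\oplus V^0\oplus V^>$ with $e\in V^0$. The subspace $W=gV^>$ is totally isotropic and $0<2\dim W<\dim V$. We have $N^+e\supset e+V^>$, and $L^0$ contains $SO_0(V^0)$, which is transitive on the negative lines of $V^0$. So Proposition \ref{orbit} gives:
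\begin{equation}\label{outside}
\text{no line contained in }W^\perp\text{ belongs to }\Omega .
\end{equation}
By \eqref{attr}, $W_\bC$ is the set of limits of the convergent sequences $\gamma_jv_j$ with $v_j\to0$ in $V_\bC$. Hence it is stable under every endomorphism of $V_\bC$ commuting with $\Gamma$.

We claim that there is $f\in\Gamma$ such that the pairing between $W$ and $fW$ is non-degenerate. This condition on $f$ is Zariski open, and the pairing between $W$ and $JW$ is non-degenerate. So it suffices to find $r\in\mathbf R(\bC)$ with $rW_\bC=JW_\bC$.

Let $U\subset\mathbf R(\bC)$ be the compact connected group with Lie algebra $\fr_k\oplus i\fr_p$. It is Zariski dense in $\mathbf R(\bC)$, is normalized by $J$, and acts on the definite space $V_u=iV_+\oplus V_-$. Lemma \ref{transitive} applies to the union of the $R$-translates of the preimage of $\Omega$ in $\widehat X$. It shows that $U$ has an open orbit on the sphere of $V_u$, so $U$ is transitive on this sphere. By the classification of Montgomery--Samelson and Borel (see \cite[7.13]{Be}) there are three cases.
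\begin{itemize}
\item[-] $U=SO(V_u)$. Then $\mathbf R(\bC)$ is transitive on the totally isotropic subspaces of dimension $\dim W<\frac12\dim V$, and $r$ exists.
\item[-] $U$ is $Sp(m)$, $Sp(m)Sp(1)$ with $m\geq2$, $G_2$, $Spin(7)$ or $Spin(9)$. All the automorphisms of these groups are inner.
\item[-] $U$ is $U(m)$, $SU(m)$ with $m\geq3$, or $Sp(m)U(1)$. The commutant of $U$ on $V_u$ is generated by an orthogonal complex structure $\iota$, so $J\iota=\pm\iota J$. With the minus sign, $i\iota$ would be a skew-adjoint involution of $V$ commuting with $\mathbf R$, and its eigenspaces would be invariant and totally isotropic. So $J$ is unitary. The normalizer of $U$ in the unitary group is $U\cdot U(1)$, hence $J$ induces an inner automorphism of $U$.
\end{itemize}
In the last two cases $J=rz$, where $r\in U$ and $z$ commutes with $U$, hence with $\Gamma$. Then $zW_\bC=W_\bC$ and $JW_\bC=rW_\bC$. This proves the claim.

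By the claim, the affine space $g(e+V^>)$ meets $(fW)^\perp$ transversally at one point. So for large $j$ there is a bounded sequence $v_j\in V^>$ with $g_j(e+v_j)\in(fW)^\perp$. On the other hand
$$g_j(e+v_j)=\gamma_jb_j\bigl(e+\exp(-Y_j)v_j\bigr),$$
and $b_j(e+\exp(-Y_j)v_j)\to be$. So for large $j$ the vector $g_j(e+v_j)$ spans a line belonging to $\Omega$. Since $f$ preserves $\Omega$, this contradicts \eqref{outside}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{klein}]
If $pq=0$ there is an invariant Riemannian metric and the statement is clear, so let $p,q\geq1$. The projection $\HH^{2p,2q+1}_\bC\to\HH^{p,q}_\bH$ is equivariant and has compact connected fibres. Taking preimages, it is enough to treat $\bK=\bC$.

Suppose that a discrete group $\Gamma\subset PU(p,q+1)$ divides a domain $\Omega\neq\HH^{p,q}_\bC$. Its preimage in $U(p,q+1)$ is a closed group, containing the unit scalars, which divides the preimage of $\Omega$ in $\HH^{2p,2q+1}_\bR$. By Proposition \ref{real}, a subgroup of finite index of $\Gamma$ preserves a totally isotropic complex subspace $I\subset\bC^{p,q+1}$ of dimension $k\geq1$. The group $\Gamma$ is finitely generated, so by Selberg's lemma we may assume that it preserves $I$ and that $M=\Gamma\backslash\Omega$ is a closed manifold.

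We conclude by showing that a power of the K\"ahler form is exact, in the spirit of \cite{BL}. Let $\ell$ be the tautological line bundle on $\HH^{p,q}_\bC$. The Chern form $\omega$ of $\ell^*$ is invariant and non-degenerate, so $[\omega]^{p+q}\neq0$ in $H^*(M,\bR)$. The bundle $\Hom(\ell,\bC^{p,q+1}/I)$ descends to $M$ together with its natural connection, whose total Chern form is $(1+\omega)^{p+q+1-k}$. Since $I$ contains no negative line, the tautological section of this bundle vanishes nowhere. So its top Chern class $[\omega]^{p+q+1-k}$ is zero, a contradiction.
\end{proof}

\section{Applications}

Combined with the openness theorem of Kassel and Tholozan, Theorem \ref{closed} shows that completeness survives deformations of any size.

\begin{proposition}\label{components}
Let $X$ be $\HH^{p,q}_\bR$ with $p>q\geq2$, or $SO_0(2n,2)/U(n,1)$ with $n\geq2$, or $SO(8,\bC)/SO(7,\bC)$. Then the complete $(G,X)$-structures on a closed manifold $M$ form a union of connected components of the space of all $(G,X)$-structures on $M$.
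\end{proposition}

\begin{proof}
These spaces have finite fundamental group, so the complete structures form a closed set by Theorem \ref{closed}. The holonomy $\rho$ of a complete structure has finite kernel, and its image acts properly discontinuously and cocompactly on $X$. A homomorphism close to $\rho$ is trivial on $\ker\rho$, because $G$ has no small subgroups. Since $X$ is rational of real corank one, this homomorphism still gives a proper action on $X$, by \cite{KT}. It therefore preserves a Riemannian metric on $X$, and any structure on $M$ with this holonomy is complete by the Hopf--Rinow theorem.
\end{proof}

By Theorem \ref{klein}, every obstruction to the existence of compact quotients of $\HH^{p,q}_\bC$ or $\HH^{p,q}_\bH$, such as those in \cite{KMT}, also applies to Kleinian manifolds. For instance the Calabi--Markus phenomenon takes the following form:

\begin{proposition}
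If $\bK=\bC$ or $\bH$ and $1\leq p\leq q$, then no closed Kleinian manifold is modelled on $\HH^{p,q}_\bK$.
\end{proposition}

\begin{proof}
The groups $G$ and $H$ have the same real rank, so only finite groups act properly discontinuously on the non-compact space $\HH^{p,q}_\bK$, by \cite{Ko}. Now apply Theorem \ref{klein}.
\end{proof}

\begin{remark}
We do not know whether Theorem \ref{klein} holds for $\bK=\bR$. Proposition \ref{real} leaves open the discrete groups which virtually preserve a totally isotropic subspace. For closed subgroups this exception does occur: the complement of a null line in $\HH^{1,1}_\bR$ is a simply transitive orbit of a Borel subgroup of $SO_0(1,2)$. The same example shows that the cohomological hypothesis cannot be dropped from Proposition \ref{criterion}.
\end{remark}

\begin{thebibliography}{KMT}

\bibitem[BL]{BL} Y. Benoist, F. Labourie, \emph{Sur les espaces homog\`enes mod\`eles de vari\'et\'es compactes}, Publ. Math. IH\'ES \textbf{76} (1992), 99--109.

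\bibitem[Be]{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Ca]{Ca} Y. Carri\`ere, \emph{Autour de la conjecture de L. Markus sur les vari\'et\'es affines}, Invent. Math. \textbf{95} (1989), 615--628.

\bibitem[DGH]{DGH} F. Diaf, B. Galiay, M. Hanounah, \emph{Completeness of closed Kleinian flat pseudo-Riemannian manifolds of signature $(2,2)$}, arXiv:2601.01276.

\bibitem[Fr]{Fr} C. Frances, \emph{Lorentzian Kleinian groups}, Comment. Math. Helv. \textbf{80} (2005), 883--910.

\bibitem[GH]{GH} W. Goldman, M. Hirsch, \emph{Affine manifolds and orbits of algebraic groups}, Trans. Amer. Math. Soc. \textbf{295} (1986), 175--198.

\bibitem[KMT]{KMT} F. Kassel, Y. Morita, N. Tholozan, \emph{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.

\bibitem[KT]{KT} F. Kassel, N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.

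\bibitem[Kl]{Kl} B. Klingler, \emph{Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante}, Math. Ann. \textbf{306} (1996), 353--370.

\bibitem[Kn]{Kn} A. W. Knapp, \emph{Lie groups beyond an introduction}, second edition, Birkh\"auser, 2002.

\bibitem[Ko]{Ko} T. Kobayashi, \emph{Proper action on a homogeneous space of reductive type}, Math. Ann. \textbf{285} (1989), 249--263.

\bibitem[Lu]{Lu} D. Luna, \emph{Sur certaines op\'erations diff\'erentiables des groupes de Lie}, Amer. J. Math. \textbf{97} (1975), 172--181.

\bibitem[Mo]{Mo} G. D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. \textbf{62} (1955), 44--55.

\bibitem[RS]{RS} R. W. Richardson, P. J. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. \textbf{42} (1990), 409--429.

\bibitem[Th]{Th} N. Tholozan, \emph{Sur la compl\'etude de certaines vari\'et\'es pseudo-riemanniennes localement sym\'etriques}, Ann. Inst. Fourier \textbf{65} (2015), 1921--1952.

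\end{thebibliography}

\end{document}
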